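\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\HH}{\mathcal H}
\newcommand{\DD}{\mathcal D}
\newcommand{\x}{\mathbf x}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dom}{\operatorname{dom}}

\begin{document}

\title[The Bekenstein bound and energy bounds]{A Bekenstein bound for
arbitrary states and energy bounds for local quantum fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

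\begin{abstract}
We consider local nets of von Neumann algebras with positive energy and a
unique vacuum, in spacetime dimension at least four. We prove that, in a ball
of radius $R$, the entropy of an arbitrary state relative to the vacuum is at
most $cRE$, where $E$ is the mean energy and $c$ is an absolute constant. The
state need not be localized, and no phase space condition is assumed. The bound
is derived from an inequality which controls a local operator on all states of
low energy by its action on the vacuum. This inequality also shows that every
Wightman field affiliated with such a net obeys polynomial energy bounds. Both
conclusions fail in dimension three.
\end{abstract}

\maketitle

\section{Introduction}

Let $O\mapsto\A(O)$ be a local net of von Neumann algebras on Minkowski space
$\R^d$, with Hamiltonian $H$, vacuum vector $\Omega$ and vacuum state $\omega$.
Denote by $O_R$ the double cone over a ball of radius $R$. How well an observer
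in $O_R$ can tell a normal state $\varphi$ from the vacuum is measured by the
relative entropy $S_R(\varphi\|\omega)$ of the two states on $\A(O_R)$.

In \cite{Bek81}, J. D. Bekenstein argued from black hole thermodynamics that a
system of radius $R$ and energy $E$ has entropy at most $2\pi RE$. In quantum
field theory this needs interpretation, because local entropies are infinite and
the number of particle species is arbitrary. H. Casini \cite{Cas08} recognized
the role of relative entropy and proved a version for half-spaces, with the
boost energy in place of $RE$. For bounded regions and the Hamiltonian itself,
R. Longo \cite{Lon25} proved in every model that
$$S_R(\varphi\|\omega)\le 2\pi R\,\varphi(H),$$
provided that $\varphi$ is a vector state \emph{localized} in $O_R$, that is,
indistinguishable from the vacuum outside $O_R$. Charged and approximately
localized states were treated by S. Hollands and R. Longo, at the price of
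correction terms \cite{HoLo25}. See \cite{HLM26} for Klein--Gordon wave packets.

Localization is a severe restriction. By analyticity, it excludes every state
with bounded energy spectrum except the vacuum. This leaves the problem of
whether the axioms imply a bound $S_R(\varphi\|\omega)\le cR\,\varphi(H)$ for
\emph{all} states, with $c$ independent of the theory.

An older problem also asks how much can happen locally at a given energy. A
Wightman field $\phi$ obeys \emph{polynomial energy bounds} if
$\phi(f)(1+H)^{-m}$ is bounded for some $m$ and all test functions $f$. These
bounds, or weaker variants, are a standing hypothesis in the work relating
fields to local algebras (\cite{FrHe81}, \cite{DSW86}, \cite{Bos05}). To our
knowledge, it was not known whether a field affiliated with a local net must
satisfy them. In the vacuum, and for spatial averages in states of bounded
energy, model independent estimates for local operators are due to H. Araki,
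K. Hepp and D. Ruelle \cite{AHR62} and to D. Buchholz \cite{Buc90}. The latter
are in terms of operator norms, so they do not apply to unbounded fields.

We solve both problems for $d\ge4$. The hypotheses are locality, translation
covariance, the spectrum condition and a unique cyclic vacuum. We call such a
net a \emph{vacuum net} (see Sect.\,2).

\bigskip\noindent
{\bf Theorem.} {\sl Let $\A$ be a vacuum net on $\R^d$, with $d\ge4$, and let
$R>0$.

\noindent{\rm(i)} For every $A\in\A(O_R)$ one has
$$\|Ae^{-RH}\|\le\|A\|^{1-\gamma}\,\|A\Omega\|^{\gamma},\qquad\gamma=2^{-16}.$$

\noindent{\rm(ii)} For every normal state $\varphi$ one has
$$S_R(\varphi\|\omega)\le 2^{17}R\,\varphi(H).$$}

The constant in (ii) is far from Bekenstein's $2\pi$, and we do not determine
its best value. The restriction on $d$ is necessary: for the free massless field
in dimension three no constant works (Remark \ref{DIM3}). Applying (i) to the
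spectral projections of a smeared field gives the answer to the second problem.

\medskip\noindent
{\bf Corollary.} {\sl In dimension $d\ge4$, every Wightman field affiliated with
a vacuum net obeys polynomial energy bounds.}

\medskip
The theorem also bounds the number of states of given energy which can be
distinguished in a ball, whatever the number of species. Moreover it shows that
the compactness conditions of Haag--Swieca and of Fredenhagen--Hertel are
equivalent (Cor.\,\ref{PHASE}).

The plan of the proof has a parallel in the work of L. Geatti and A. Iannuzzi on
invariant envelopes of holomorphy \cite{GeIa13}, which builds on \cite{Nee98}.
They restrict an equivariant extension problem to embedded complexified orbits
of small groups, among them pairwise commuting subgroups of rank one, where the
function theory is explicit. When one such orbit is too thin, they move it in a
continuous family until an open set is swept out.

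In our case the small groups are one-parameter groups of local unitaries. To an
event $Y$ which is rare in the vacuum we attach a positive local operator $Q$,
whose logarithm $X$ is large when $Y$ occurs. The group $Q^{it}$ acts on the
energy-momentum operators by conjugation. Its complexified orbit map sends a
strip into a strip, and this bounds the energy cost of $Q^{it}$ (the rank-one
case). The translates of this group to the points of a spatial lattice commute.
Positivity of the energy along their joint orbit bounds the gradient of
$u(\x)=\varphi(X(\x))-\omega(X)$ on the lattice. By sliding the lattice we bound
the Dirichlet integral of $u$ (reduction 1). Since $u$ vanishes at infinity and
balls in $\R^3$ have positive capacity, $u(0)$ is controlled by the energy
(reduction 2). A continuation to imaginary values of $t$ then turns this estimate
for $\log Q$ into one for a power of $Q$ (the extension lemma).

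Several devices are classical. Testing positivity of the energy against a
product of local unitaries is the idea behind spin wave arguments such as
\cite{Pfi81}. The extension lemma follows L. Gross's passage from logarithmic
Sobolev inequalities to hypercontractivity \cite{Gro75}. Constants are removed
by the tensor power trick, and (ii) is deduced from (i) by quantum hypothesis
testing (\cite{HiPe91}, \cite{Oga11}).

Section 2 contains the axioms and two standard lemmas. The operator $Q$ is
constructed in Section 3, and its orbits are studied in Section 4. Section 5
contains the proof of the theorem and its consequences.

\section{Preliminaries}

Write the points of $\R^d$ as $x=(x^0,\x)$, denote by $|\cdot|$ the Euclidean
norm, and set $O_R=\{x:|x^0|+|\x|<R\}$. A double cone is a translate of some
$O_R$. A \emph{vacuum net} assigns to every double cone $O$ a von Neumann algebra
$\A(O)$ on a Hilbert space $\HH$, subject to the following conditions.

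\begin{itemize}
\item[(A1)] If $O\subset O'$, then $\A(O)\subset\A(O')$. If $O$ and $O'$ are
spacelike separated, then $\A(O)$ and $\A(O')$ commute.
\item[(A2)] There is a strongly continuous unitary representation
$U(x)=e^{i(x^0H-\x\cdot\mathbf P)}$ of $\R^d$ with
$U(x)\A(O)U(x)^*=\A(O+x)$.
\item[(A3)] The joint spectrum of $(H,\mathbf P)$ lies in
$\{p^0\ge|\mathbf p|\}$.
\item[(A4)] The kernel of $H$ is spanned by a unit vector $\Omega$, which is
cyclic for the union of the algebras $\A(O)$.
\end{itemize}

By (A3), the kernel of $H$ is the space of $U$-invariant vectors. Put
$\omega=\la\Omega,\cdot\,\Omega\ra$, $B(x)=U(x)BU(x)^*$ and $B(\x)=B(0,\x)$. An
operator is \emph{local} if it lies in some $\A(O)$. A normal state $\varphi$ is
given by a density matrix on $\HH$, and $\varphi(H)\in[0,\infty]$ is its mean
energy.

The class of vacuum nets is stable under rescaling of $\R^d$. It is also stable
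under tensor powers: the algebras $\A(O)^{\otimes N}$ and the representation
$U^{\otimes N}$ satisfy (A1)--(A4), with vacuum $\Omega^{\otimes N}$. We denote
the corresponding Hamiltonian by $H_N$.

The following fact is well known.

\begin{lemma}\label{LIMIT}
If $B$ is local, then $B(\x)\to\omega(B)1$ weakly as $|\x|\to\infty$.
\end{lemma}

\begin{proof}
Let $C=C^*$ be a bounded operator commuting with all local operators, and let
$B'$ be local and self-adjoint. The function
$$t\mapsto\la C\Omega,e^{itH}B'\Omega\ra=\omega\big(CB'(t,0)\big)$$
is real, and it is the Fourier transform of a complex measure on $[0,\infty)$.
Hence that measure is concentrated at $0$, and (A4) gives
$\omega(CB')=\omega(C)\omega(B')$. Since $\Omega$ is cyclic, it follows that
$C\Omega=\omega(C)\Omega$, and then that $C=\omega(C)1$.

By (A1), every weak limit point of $B(\x)$ commutes with all local operators. So
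it is a scalar, and evaluation in $\omega$ shows that the scalar is $\omega(B)$.
\end{proof}

Let $\varphi$ and $\eta$ be normal positive functionals on a von Neumann algebra
$M$ in standard form. Denote by $\xi_\varphi$ the vector in the natural cone
representing $\varphi$, and by $\Delta_{\eta,\varphi}$ the relative modular
operator. Suppose both are states, and let $\mu$ be the spectral measure of
$\Delta_{\eta,\varphi}$ at $\xi_\varphi$. Then $\int\lambda\,d\mu\le1$, and
Araki's relative entropy is
$$S(\varphi\|\eta)=-\int_{[0,\infty)}\log\lambda\,d\mu(\lambda)\in[0,\infty]$$
(see \cite{OhPe93}, Ch.\,5). We write $S_R$ for the relative entropy of the
restrictions to $\A(O_R)$.

By a theorem of Y. Ogata \cite{Oga11}, for all normal positive functionals and
all $0<\alpha<1$ one has
\begin{equation}\label{OGATA}
\varphi(1)+\eta(1)-\|\varphi-\eta\|\le
2\,\|\Delta_{\eta,\varphi}^{\alpha/2}\,\xi_\varphi\|^2 .
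\end{equation}
The left side equals $2\varphi(1-P)+2\eta(P)$, where $P\in M$ is the support of
the positive part of $\varphi-\eta$. This gives the direct half of the quantum
Stein lemma (cf.\,\cite{HiPe91}).

\begin{lemma}\label{TESTS}
Let $\varphi,\eta$ be normal states on $M$ and let $0<\sigma<S(\varphi\|\eta)$.
Then there are projections $P_N\in M^{\otimes N}$ with
$\varphi^{\otimes N}(P_N)\to1$ and $\eta^{\otimes N}(P_N)\le e^{-N\sigma}$.
\end{lemma}

\begin{proof}
As $\alpha$ decreases from $1$ to $0$, the function $(1-\lambda^\alpha)/\alpha$
increases from $1-\lambda$ to $-\log\lambda$. By monotone convergence, there is
$\alpha\in(0,1)$ with
$\int\lambda^\alpha d\mu<1-\alpha\sigma\le e^{-\alpha\sigma}$. Apply
(\ref{OGATA}) to $\varphi^{\otimes N}$ and $e^{N\sigma}\eta^{\otimes N}$. We
obtain projections $P_N$ such that
$$\varphi^{\otimes N}(1-P_N)+e^{N\sigma}\eta^{\otimes N}(P_N)\le
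\Big(e^{\alpha\sigma}\int\lambda^\alpha d\mu\Big)^N.$$
The number in brackets is smaller than $1$.
\end{proof}

For fields we use the weak notion of affiliation, in which closed extensions are
allowed (cf.\,\cite{DSW86}). Fields with several components are treated one
Hermitian component at a time.

\begin{defi}\label{FIELD}
A Wightman field affiliated with $\A$ is a linear map $f\mapsto\phi(f)$ from
$\mathcal S(\R^d)$ to the operators $\DD\to\DD$, where $\DD\ni\Omega$ is a dense
$U$-invariant subspace, such that

\noindent{\rm(i)} the matrix elements of $\phi$ on $\DD$ are tempered
distributions, $\phi(f)$ is symmetric for real $f$, and
$U(x)\phi(f)U(x)^*=\phi(f(\cdot-x))$;

\noindent{\rm(ii)} for every double cone $O$ and every real
$f\in C_c^\infty(O)$, there is a closed operator $T$ affiliated with $\A(O)$ with
$\phi(f)\subset T\subset\phi(f)^*$.
\end{defi}

\section{Regularization of local events}

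We begin with some elementary facts. Let $K$ be a self-adjoint operator. Call a
bounded operator $B$ \emph{$K$-smooth} if $t\mapsto e^{itK}Be^{-itK}$ is smooth in
norm, and denote by $\delta B$ the derivative at $t=0$. Differentiation of
$e^{itK}B\psi=(e^{itK}Be^{-itK})e^{itK}\psi$ shows that $B$ preserves $\dom K$
and that
\begin{equation}\label{COMM}
KB=BK-i\,\delta B\qquad\hbox{on }\dom K .
\end{equation}
Holomorphic functional calculus preserves $K$-smoothness, and Duhamel's formula
reads
\begin{equation}\label{DUHAMEL}
\delta(e^B)=\int_0^1e^{(1-r)B}\,\delta B\,e^{rB}\,dr .
\end{equation}

From now on $\A$ is a vacuum net and $d\ge4$. In this section and the next we
only use the translations in the subspace $\R^4$ spanned by the first four
coordinate vectors $e_0,\dots,e_3$. For $v\in\R^4$, let $K_v$ be the self-adjoint
generator of $t\mapsto U(tv)$, and write $\partial_v$ for the corresponding
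derivation $\delta$. Thus $K_{e_0}=H$.

Fix a number $L>0$ and an operator $Y$ such that
\begin{equation}\label{EVENT}
Y\in\A(O_1),\qquad0\le Y\le1,\qquad\omega(Y)\le e^{-L}.
\end{equation}
We replace $Y$ by an operator which satisfies a Harnack inequality. Let $\nu$ be
the multiple of Lebesgue measure on $\R^4$ which gives mass $1$ to the ball
$\{|y|\le2\}$. Choose a smooth function $h\colon\R^4\to[0,1]$, supported in this
ball, equal to $1$ on $\{|y|\le\frac12\}$, with $|\nabla h|\le1$. Define
$$Q:=1+\int\big(e^{Lh(y)}-1\big)\,Y(y)\,d\nu(y),\qquad X:=\log Q,\qquad
Z:=\int_{|y|\le1/2}Y(y)\,d\nu(y),$$
where the integrals are taken in the weak sense. Note that $Q\ge1$ and
$0\le Z\le1$.

\begin{prop}\label{REG}
The maps $x\mapsto Q(x)$ and $x\mapsto X(x)$ are smooth in norm on $\R^4$. For
every $v\in\R^4$ the following hold.

\noindent{\rm(i)} The operators $Q$, $X$ and $\partial_vX$ lie in $\A(O_4)$.

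\noindent{\rm(ii)} $-L|v|\,Q\le\partial_vQ\le L|v|\,Q$.

\noindent{\rm(iii)} $\omega(X)\le\log2$ and $e^LZ\le Q$.
\end{prop}

\begin{proof}
The function $w=e^{Lh}-1$ is smooth with compact support, and
$Q(x)=1+\int w(y-x)Y(y)\,d\nu(y)$. This gives smoothness.

(i) If $|y|\le2$, then $|y^0|+|\mathbf y|\le2\sqrt2<3$. Hence $Q(x)$ and $X(x)$
lie in $\A(O_4)$ for all small $x$.

(ii) One has $\partial_vQ=-\int\partial_vw(y)\,Y(y)\,d\nu$ and
$|\partial_vw|\le L|v|(w+1)$. Since $0\le Y(y)\le1$, it follows that
$$\pm\partial_vQ\le L|v|\int_{|y|\le2}(w(y)+1)\,Y(y)\,d\nu(y)\le L|v|\,Q .$$

(iii) One has $\omega(Q)\le1+e^L\omega(Y)\le2$, and
$\omega(X)\le\log\omega(Q)$ by Jensen's inequality. Finally
$Q\ge1+(e^L-1)Z\ge e^LZ$.
\end{proof}

\section{Complexified orbits of the energy}

Throughout this section $L$, $Q$ and $X$ are as in Section 3, and
$\kappa:=2^{14}$. The aim is Lemma \ref{EXTENSION}, which bounds a small power of
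$Q$ on states of low energy.

\bigskip\noindent
{\bf The rank-one case.} We first treat a single group $Q^{it}$. Fix
$v\in\R^4$. By (\ref{COMM}), for every $z\in\C$ one has
\begin{equation}\label{ORBIT}
Q^{-iz}K_vQ^{iz}=K_v+F_v(z)\quad\hbox{on }\dom K_v,\qquad
F_v(z):=-i\,Q^{-iz}\,\partial_v(Q^{iz}).
\end{equation}
The norms of $X$ and $\partial_vX$ may both be of order $L$, so a naive estimate
for the second derivative of $F_v$ is of order $L^2$. The point of the next lemma
is that the true bound is linear in $L$.

\begin{lemma}\label{RANKONE}
Let $\psi$ be a unit vector, let $a\ge L|v|$, and set
$f(z)=\la\psi,F_v(z)\psi\ra$ and $b=\la\psi,\partial_vX\,\psi\ra\in\R$. Then

\noindent{\rm(i)} $|b|\le a$;

\noindent{\rm(ii)} $f(t)$ is real and $f(t)\le bt+4at^2$, for all $t\in\R$;

\noindent{\rm(iii)} $|\re f(it)|\le16at^2$, for all real $t$ with
$|t|\le\frac14$.
\end{lemma}

\begin{proof}
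Put $G(z)=Q^{-iz}\,\partial_vX\,Q^{iz}$. This is an entire function, bounded on
horizontal strips, with $G(z)^*=G(\bar z)$. Formula (\ref{DUHAMEL}) with $B=izX$
gives
\begin{equation}\label{PRIMITIVE}
F_v(z)=\int_0^zG(\zeta)\,d\zeta .
\end{equation}
Hence $f$ is entire and real on $\R$, with $f(0)=0$ and $f'(0)=b$. Moreover
$\im f$ is bounded on horizontal strips, since $f'$ is.

Formula (\ref{DUHAMEL}) with $B=X$ gives
$$D:=Q^{-1/2}\,\partial_vQ\,Q^{-1/2}=\int_{-1/2}^{1/2}G(ir)\,dr,$$
and $\|D\|\le a$ by Proposition \ref{REG}(ii). Therefore, for real $t$,
$$F_v(t+\tfrac i2)-F_v(t-\tfrac i2)=i\,Q^{-it}DQ^{it},$$
and so $|\im f(t\pm\frac i2)|\le a/2$. Apply the maximum principle for bounded
harmonic functions to the upper and lower halves of the strip
$\{|\im z|\le\frac12\}$. It yields
$$|\im f(z)|\le a\,|\im z|\le a/2\qquad\hbox{for }|\im z|\le\tfrac12 .$$
Letting $z\to0$ along the imaginary axis proves (i).

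For $|\im z|<\frac12$ and $\rho=\frac12-|\im z|$, the Taylor expansion of $f$ at
$z$ gives
$$f''(z)=\frac{2i}{\pi\rho^2}\int_0^{2\pi}
\im f(z+\rho e^{i\theta})\,e^{-2i\theta}\,d\theta .$$
Thus $|f''(z)|\le2a/\rho^2$. In particular $|f''|\le8a$ on $\R$, and
$|f''|\le32a$ on $\{|\im z|\le\frac14\}$. Now (ii) and (iii) follow from
Taylor's formula, because $\re(ibt)=0$.
\end{proof}

Part (i) is a form of the inequality between the geometric and the logarithmic
mean of operators (see \cite{HiKo99}).

\bigskip\noindent
{\bf Reduction 1.} Next we combine many commuting copies of the rank-one case.
Given a unit vector $\psi\in\dom H$, set
$$E:=\la\psi,H\psi\ra,\qquad
u(\x):=\la\psi,X(\x)\psi\ra-\omega(X),\quad\x\in\R^3 .$$

\begin{prop}\label{REDUCTION1}{\bf(Reduction 1)}
One has $\displaystyle\int_{\R^3}|\nabla u|^2\,d\x\le3\kappa LE$.
\end{prop}

\begin{proof}
Fix $k\in\{1,2,3\}$ and let $v=e_0\pm e_k$. By (A3), the operator $K_v$ is
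non-negative and its domain contains $\dom H$.

Let $\x_1,\dots,\x_n$ be distinct points of a translate of the lattice $8\Z^3$.
The double cones $O_4+(0,\x_j)$ are pairwise spacelike separated. Denote by $Q_j$
and $F_j(z)$ the translates of $Q$ and $F_v(z)$ by $\x_j$. By Proposition
\ref{REG}(i) and (\ref{PRIMITIVE}), they lie in $\A(O_4+(0,\x_j))$. In particular
$F_j(z)$ commutes with $Q_l$ for $l\ne j$.

For real $t_1,\dots,t_n$ consider the unitary operator
$V=Q_1^{it_1}\cdots Q_n^{it_n}$. It preserves $\dom K_v$, and repeated use of
(\ref{ORBIT}) gives
$$V^*K_vV=K_v+\sum_jF_j(t_j)\qquad\hbox{on }\dom K_v .$$
The left side is non-negative. Apply Lemma \ref{RANKONE}(ii), with $a=2L$, to the
vectors $U(0,\x_j)^*\psi$. We obtain
$$0\le\la\psi,K_v\psi\ra+\sum_j\big(b_j^\pm t_j+8Lt_j^2\big),\qquad
b_j^\pm:=\la\psi,(\partial_{e_0\pm e_k}X)(\x_j)\,\psi\ra .$$
The choice $t_j=-b_j^\pm/(16L)$ yields
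$$\sum_j(b_j^\pm)^2\le32L\,\la\psi,K_{e_0\pm e_k}\psi\ra .$$
Add these two inequalities. The right sides sum to $64LE$. Since
$b_j^+-b_j^-=2\,\partial_ku(\x_j)$, one has
$(b_j^+)^2+(b_j^-)^2\ge2\,\partial_ku(\x_j)^2$. Therefore
$\sum_j\partial_ku(\x_j)^2\le32LE$. Summing over $k$ and exhausting the lattice,
we get
$$\sum_{\mathbf q\in8\Z^3}|\nabla u(\x+\mathbf q)|^2\le96LE
\qquad\hbox{for every }\x\in\R^3 .$$
Now slide the lattice, that is, integrate over $\x\in[0,8)^3$. Since
$96\cdot8^3=3\kappa$, the statement follows.
\end{proof}

\bigskip\noindent
{\bf Reduction 2.} We now pass from the gradient of $u$ to its value at the
origin. This is the step which needs three space dimensions and the uniqueness
of the vacuum.

\begin{prop}\label{REDUCTION2}{\bf(Reduction 2)}
For every unit vector $\psi\in\dom H$ one has
$$\la\psi,X\psi\ra\le\log2+\tfrac12L+\kappa\,\la\psi,H\psi\ra .$$
\end{prop}

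\begin{proof}
Let $\bar u$ be the mean of $u$ over the sphere $\{|\x|=\frac14\}$. By Lemma
\ref{LIMIT}, the function $u$ tends to $0$ at infinity. Integration along rays,
the Cauchy--Schwarz inequality and Proposition \ref{REDUCTION1} give
$$|\bar u|\le\frac1{4\pi}\int_{|\x|>1/4}\frac{|\nabla u|}{|\x|^2}\,d\x
\le\Big(\frac1\pi\int_{\R^3}|\nabla u|^2d\x\Big)^{1/2}
\le\sqrt{\kappa LE}\le\tfrac14L+\kappa E .$$
By Lemma \ref{RANKONE}(i), applied to the translates of $\psi$, one has
$|\nabla u|\le L$ everywhere. Hence $u(0)\le\bar u+\frac14L$. Finally
$\omega(X)\le\log2$ by Proposition \ref{REG}(iii).
\end{proof}

\bigskip\noindent
{\bf The extension lemma.} The exponential function is not operator monotone, so
Proposition \ref{REDUCTION2} cannot simply be exponentiated. Instead we move in
the imaginary directions of the groups $Q^{it}$ and $e^{itH}$ simultaneously.

\begin{lemma}\label{EXTENSION}{\bf(Extension lemma)}
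For $s=1/(2\kappa)=2^{-15}$ one has
$$\|Q^se^{-H/2}\|^2\le2\,e^{3sL/2}.$$
\end{lemma}

\begin{proof}
Let $\psi\in\dom H$ and set $\chi(t)=Q^te^{-\kappa tH}\psi$, for $0\le t\le s$.
This curve is continuously differentiable and lies in $\dom H$. By (\ref{ORBIT})
with $v=e_0$ and $z=it$,
$$\chi'(t)=\big(X-\kappa H-\kappa F_{e_0}(it)\big)\chi(t).$$
Proposition \ref{REDUCTION2} and Lemma \ref{RANKONE}(iii), with $a=L$, then give
$$\frac12\frac d{dt}\|\chi\|^2\le
\big(\log2+\tfrac12L+16\kappa Lt^2\big)\|\chi\|^2
\le\big(\log2+\tfrac34L\big)\|\chi\|^2,$$
because $16\kappa s^2=4/\kappa\le\frac14$. Consequently
$\|\chi(s)\|^2\le2^{2s}e^{3sL/2}\|\psi\|^2$. Since $\dom H$ is dense, the lemma
follows.
\end{proof}

\section{The main theorem}

We now prove the theorem stated in the introduction, and then derive the energy
bounds (Cor.\,\ref{ENERGY}) and two consequences concerning phase space
(Cor.\,\ref{PHASE}).

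\begin{theorem}\label{MAIN}
Let $\A$ be a vacuum net on $\R^d$, with $d\ge4$. Let $R>0$ and
$\gamma=2^{-16}$.

\noindent{\rm(i)} For every $A\in\A(O_R)$ one has
$\|Ae^{-RH}\|\le\|A\|^{1-\gamma}\|A\Omega\|^\gamma$.

\noindent{\rm(ii)} For every normal state $\varphi$ one has
$S_R(\varphi\|\omega)\le2^{17}R\,\varphi(H)$.
\end{theorem}

\begin{proof}
(i) By rescaling we may assume that $R=1$ and $\|A\|=1$. If $\|A\Omega\|=1$,
there is nothing to prove. Otherwise take any $L>0$ with
$\|A\Omega\|^2\le e^{-L}$. Then $Y=A^*A$ satisfies (\ref{EVENT}). Let $Q$ and $Z$
be the associated operators, and let $s=2^{-15}=2\gamma$.

\smallskip\noindent{\it Step 1: an averaged estimate.}
One has $0\le Z\le1$ and $Z\le e^{-L}Q$. As $2s\le1$, the function
$\lambda\mapsto\lambda^{2s}$ is operator monotone. Hence
$Z\le Z^{2s}\le e^{-2sL}Q^{2s}$. By Lemma \ref{EXTENSION}, for every
$\psi\in\HH$,
\begin{equation}\label{AVERAGE}
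\int_{|x|\le1/2}\|AU(x)e^{-H/2}\psi\|^2\,d\nu(x)
=\la e^{-H/2}\psi,Ze^{-H/2}\psi\ra\le2e^{-\gamma L}\|\psi\|^2 .
\end{equation}

\noindent{\it Step 2: removal of the average.}
If $y\in\R^4$ and $|y|<\frac14$, then
$|y^0p^0-\mathbf y\cdot\mathbf p|\le\frac12p^0$ on the joint spectrum. Therefore
$z\mapsto U(z)e^{-H}\psi$, defined by the functional calculus, is holomorphic on
the tube $\{x+iy\in\C^4:|y|<\frac14\}$. Moreover
$$U(x+iy)e^{-H}\psi=U(x)e^{-H/2}\psi_y,\qquad\hbox{with }\|\psi_y\|\le\|\psi\|.$$
The function $z\mapsto\|AU(z)e^{-H}\psi\|^2$ is plurisubharmonic, so its value at
$0$ is at most its mean over the ball $\{|z|<\frac14\}$. Integrate first in $x$,
using (\ref{AVERAGE}) for $\psi_y$, and then in $y$. This gives
$\|Ae^{-H}\|^2\le C^2e^{-\gamma L}$, with an absolute constant $C$. By the choice
of $L$,
$$\|Ae^{-H}\|\le C\,\|A\Omega\|^\gamma .$$

\noindent{\it Step 3: removal of the constant.}
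The last inequality holds in every vacuum net. For $A^{\otimes N}$ in the $N$-th
tensor power it reads $\|Ae^{-H}\|^N\le C\|A\Omega\|^{\gamma N}$. Take $N$-th
roots and let $N\to\infty$.

\medskip\noindent
(ii) We may assume that $\varphi(H)<\infty$ and $S_R(\varphi\|\omega)>0$. Let
$E>\varphi(H)$ and $0<\sigma<S_R(\varphi\|\omega)$. By Lemma \ref{TESTS}, there
are projections $P_N\in\A(O_R)^{\otimes N}$ with
$$\varphi^{\otimes N}(P_N)\to1,\qquad
\|P_N\Omega^{\otimes N}\|^2\le e^{-N\sigma}.$$
Let $\Pi_N$ be the spectral projection of $H_N$ for $[0,NE]$. By the law of large
numbers, $\varphi^{\otimes N}(\Pi_N)\to1$. The Cauchy--Schwarz inequality then
gives $\varphi^{\otimes N}(P_N\Pi_N)\to1$, and hence $\|P_N\Pi_N\|\to1$. On the
other hand, part (i) for the tensor power yields
$$\|P_N\Pi_N\|\le e^{NRE}\,\|P_Ne^{-RH_N}\|\le e^{N(RE-\gamma\sigma/2)} .$$
It follows that $\sigma\le2RE/\gamma=2^{17}RE$. Let $\sigma$ tend to
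$S_R(\varphi\|\omega)$ and $E$ tend to $\varphi(H)$.
\end{proof}

\begin{cor}\label{ENERGY}
Let $\phi$ be a Wightman field affiliated with a vacuum net on $\R^d$, with
$d\ge4$. Then there are an integer $m$ and a continuous norm $\|\cdot\|_*$ on
$\mathcal S(\R^d)$ such that
$$\|\phi(f)\psi\|\le\|f\|_*\,\|(1+H)^m\psi\|$$
for all $f\in\mathcal S(\R^d)$ and all $\psi\in\DD\cap\dom H^m$.
\end{cor}

\begin{proof}
It is enough to consider real $f$. Set $p=2/\gamma=2^{17}$. The $2p$-point
function of $\phi$ is a separately continuous multilinear form on a Fr\'echet
space, so it is jointly continuous. Hence there are $k$ and $c>0$ such that
$$\|\phi(f)^p\Omega\|^{1/p}\le c\,\|f\|_{C^k}\qquad
\hbox{for all real }f\in C_c^\infty(O_1).$$

Let $0<R\le1$, let $0\ne f\in C_c^\infty(O_R)$, and put $M=c\|f\|_{C^k}$. Let $T$
be the closed operator of Definition \ref{FIELD}(ii). Both $T$ and $T^*$ extend
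$\phi(f)$, and $p$ is even. Therefore $|T|^p\Omega=\phi(f)^p\Omega$. For $j\ge0$,
let $P_j\in\A(O_R)$ be the spectral projection of $|T|$ for the interval
$(2^jM,2^{j+1}M]$. Then $\|P_j\Omega\|\le2^{-jp}$, and Theorem \ref{MAIN}(i) gives
$\|P_je^{-RH}\|\le4^{-j}$. It follows that $e^{-RH}$ maps $\HH$ into $\dom T$, and
that
$$\|Te^{-RH}\|\le M+\sum_{j\ge0}2^{j+1}M\,4^{-j}=5M .$$
Passing to adjoints, we obtain
\begin{equation}\label{SMALL}
\|e^{-RH}\phi(f)\chi\|\le5c\,\|f\|_{C^k}\|\chi\|,\qquad\chi\in\DD .
\end{equation}
By covariance, (\ref{SMALL}) holds whenever $f$ is supported in a translate of
$O_R$.

Choose a real $\vartheta\in C_c^\infty(O_1)$ and a lattice $\Lambda\subset\R^d$
with $\sum_{q\in\Lambda}\vartheta(\cdot-q)=1$. For $f\in\mathcal S(\R^d)$ put
$f_q(x)=f(x)\,\vartheta(x/R-q)$. Then $f=\sum_qf_q$ in $\mathcal S(\R^d)$, and
$$\sum_q\|f_q\|_{C^k}\le c'R^{-k-d}\,[f],\qquad
[f]:=\sup_{x,\ |\alpha|\le k}(1+|x|)^{d+1}|\partial^\alpha f(x)|,$$
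with $c'$ independent of $R$ and $f$. The map $f\mapsto\phi(f)\chi$ is continuous
in norm, since the form $\la\phi(f)\chi,\phi(g)\chi\ra$ is jointly continuous.
So (\ref{SMALL}) implies
$$\|e^{-RH}\phi(f)\chi\|\le5cc'\,\min(R,1)^{-k-d}\,[f]\,\|\chi\|
\qquad\hbox{for all }R>0 .$$
Take $m=k+d+1$ and use the identity
$$(1+H)^{-m}=\frac1{(m-1)!}\int_0^\infty R^{m-1}e^{-R}e^{-RH}\,dR .$$
It gives $\|(1+H)^{-m}\phi(f)\chi\|\le c''[f]\,\|\chi\|$ for $\chi\in\DD$. Since
$$\la\chi,\phi(f)\psi\ra=\la(1+H)^{-m}\phi(f)\chi,(1+H)^m\psi\ra$$
and $\DD$ is dense, the corollary follows.
\end{proof}

In the next statement, condition (a) is the compactness criterion of R. Haag and
J. A. Swieca \cite{HaSw65}, and condition (b) is the one proposed by
K. Fredenhagen and J. Hertel. They are compared in \cite{BuPo90}.

\begin{cor}\label{PHASE}
Let $\A$ be a vacuum net on $\R^d$, with $d\ge4$.

\noindent{\rm(i)} Let $\varphi_1,\dots,\varphi_n$ be normal states with
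$\varphi_j(H)\le E$. Assume that there are positive operators $Y_j\in\A(O_R)$ with
$\sum_jY_j\le1$ and $\varphi_j(Y_j)\ge\frac12$ for all $j$. Then
$n\le4\exp(2^{18}RE)$.

\noindent{\rm(ii)} Denote by $\mathcal B_R$ the unit ball of $\A(O_R)$. The
following conditions are equivalent.
\begin{itemize}
\item[\rm(a)] For all $R,E>0$, the set $1_{[0,E]}(H)\,\mathcal B_R\,\Omega$ is
precompact in $\HH$.
\item[\rm(b)] For all $R,\beta>0$, the set
$e^{-\beta H}\mathcal B_R\,e^{-\beta H}$ is precompact in the operator norm.
\end{itemize}
\end{cor}

\begin{proof}
(i) For some $j$ one has $\omega(Y_j)\le1/n$. Relative entropy does not increase
under the measurement $\{Y_j,1-Y_j\}$ (see \cite{OhPe93}, Ch.\,5). Hence
$S_R(\varphi_j\|\omega)\ge\frac12\log n-\log2$, and Theorem \ref{MAIN}(ii)
applies.

(ii) Clearly (b) implies (a). Assume (a). For $0<\tau\le R$ and
$A\in\mathcal B_R$, set
$A_\tau=\tau^{-1}\int_0^\tau A(t,0)\,dt\in\mathcal B_{2R}$. Then
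$$\|e^{-\beta H}(A-A_\tau)e^{-\beta H}\|\le2\tau/\beta .$$
So it suffices to show that, for fixed $\tau$, the operators $A_\tau e^{-\beta H}$
form a precompact set. One has $A_\tau\Omega=g(H)A\Omega$, where
$g(\lambda)=\tau^{-1}\int_0^\tau e^{it\lambda}dt$ is bounded and vanishes at
infinity. By (a), the vectors $A_\tau\Omega$ form a precompact set. Theorem
\ref{MAIN}(i) and the three lines theorem for $z\mapsto Be^{-zH}$ give
$$\|Be^{-\beta H}\|\le\|B\|^{1-\theta}\|B\Omega\|^\theta,\qquad
B\in\A(O_{2R}),\quad\theta=\gamma\min\Big(1,\frac\beta{2R}\Big).$$
Applied to the differences $B=A_\tau-A'_\tau$, this proves the claim.
\end{proof}

\begin{remark}\label{DIM3}
The free massless scalar field in dimension $d=3$ generates a vacuum net.
Consider the coherent states $\varphi_\varepsilon$ associated with the classical
solutions
$$g_\varepsilon(t,\x)=\Big(\log\frac1\varepsilon\Big)^{-1/2}
\int_{\varepsilon<|\mathbf k|<1}
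\frac{\cos(t|\mathbf k|)\,e^{i\mathbf k\cdot\x}}{|\mathbf k|^2}\,d\mathbf k .$$
Their mean energy does not depend on $\varepsilon$. Since only frequencies at most
$1$ occur, every moment of $H$ stays bounded as $\varepsilon\to0$. Fix a real
$f\in C_c^\infty(O_R)$ with $\int f=1$. In the state $\varphi_\varepsilon$, the
observable $\phi(f)$ is Gaussian, with the same variance as in the vacuum and with
mean $\int fg_\varepsilon\sim2\pi(\log\frac1\varepsilon)^{1/2}$. Hence
$S_R(\varphi_\varepsilon\|\omega)\to\infty$, and $\phi$ obeys no polynomial energy
bound. Thus Theorem \ref{MAIN} and Corollary \ref{ENERGY} are false for $d=3$,
whatever the constants.
\end{remark}

\begin{remark}
No attempt was made to optimize the constants. The method loses a fixed factor in
reduction 1, where only spacelike separated copies of $Q$ are used at one time. We
do not know whether Theorem \ref{MAIN}(ii) holds for all states with the constant
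$2\pi$, which is valid for localized states by \cite{Lon25}.
\end{remark}

\end{document}
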